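\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\U}{\mathcal U}

\begin{document}
\title{Distinguished Representations without Tameness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the fixed group of an involution $\theta$ of a connected reductive group $G$ over a nonarchimedean local field of odd residual characteristic. For every irreducible smooth representation $V$ of $G$, we describe $\Hom_H(V,\C)$ in terms of finite groups attached to the $\theta$-fixed points of the building. Neither $G$ nor $V$ is assumed to be tame, and $V$ need not be supercuspidal. We also prove that an invariant form is relatively cuspidal exactly when it is supported on the fixed points. This is an analogue for symmetric spaces of the compact induction conjecture. For supercuspidal $V$ the description becomes a closed formula, which carries the theorem of Hakim and Murnaghan over to all supercuspidal representations of all reductive groups.
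\end{abstract}
\maketitle

\section{Introduction}

\subsection{General overview}
Throughout, $F$ is a nonarchimedean local field of residual characteristic $p$, and $G$ is the group of rational points of a connected reductive $F$-group, with center $Z$. Representations are smooth and complex. Given an $F$-automorphism $\theta$ of order two, with fixed group $H=G^\theta$, the basic problem of harmonic analysis on $H\backslash G$ is to find $\Hom_H(V,\C)$ for irreducible $V$.

Hakim and Murnaghan \cite{HM} treated the case in which $p$ is odd and $V$ is one of the tame supercuspidal representations of Yu \cite{Y}. Their answer has three parts. A conjugate of the inducing datum contributes only if its point in the building is fixed by $\theta$. The pro-$p$ part of a contributing datum is $\theta$-symmetric and carries a unique invariant form. What remains is a multiplicity for a finite group.

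Their proof works through the twisted Levi subgroups, generic characters and Heisenberg groups of Yu's construction, and these are not available for a wild group or a wild representation. It is also confined to supercuspidal representations. The building blocks for $H\backslash G$ are the relatively cuspidal representations of Kato and Takano \cite{KT}, and these are often not supercuspidal.

We show that, for odd $p$, an answer of the same shape holds for every $G$ and every irreducible $V$. Yu's data are replaced by a class of representations of pro-$p$ groups that is defined by a stability condition.

\subsection{The main theorems}
Let $\B$ be the reduced building of $G$. For $x\in\B$, let $G_x$ be the stabilizer, let $G_{x,t}$ be the Moy--Prasad groups, and put $K_x=G_{x,0+}$. Two parabolic subgroups are \emph{opposite at $x$} if they are opposite and $x$ lies in the building of their common Levi subgroup. For an irreducible representation $\sigma$ of $K_x$ and $t>0$, put
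\[
\Sigma_t(\sigma)=\{P=MN \mid \sigma^{N\cap G_{x,t}}\neq0\}.
\]
Here $P$ runs over the parabolic $F$-subgroups of $G$, including $G$ itself.

\begin{definition}
We call $\sigma$ \emph{$t$-semisimple} if some minimal member of $\Sigma_t(\sigma)$ is opposite at $x$ to a member of $\Sigma_t(\sigma)$. We call $\sigma$ \emph{polystable} if it is $t$-semisimple for all $t>0$. For a representation $V$ of $G$, we write $V_x$ for the sum of its polystable $K_x$-subrepresentations.
\end{definition}

The trivial representation is polystable. When $V$ is irreducible, we will see that the spaces $V_x$ are finite-dimensional, that they span $V$, and that $V_y\subset V_x$ for all $y$ near $x$.

Now let $p$ be odd. Let $\B^\theta$ be the set of fixed points of $\theta$, and put $H_x=H\cap G_x$. Let $\chi$ be a character of $H$ that is trivial on every $H\cap K_x$; for example, $\chi$ may be trivial or quadratic. For $x\in\B^\theta$, let $\mathcal P_x$ be the set of polystable $\sigma$ with $\sigma^{K_x^\theta}\ne0$. For $\sigma\in\mathcal P_x$, let $H_\sigma$ be its stabilizer in $H_x$, and put
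\[
m_\sigma(V)=\sigma^{K_x^\theta}\otimes\Hom_{K_x}(\sigma,V)\subset V .
\]
The group $H_\sigma$ acts on $m_\sigma(V)$ through a subgroup of $G_x/K_x$, a group that is finite modulo $Z$.

\begin{theorem}\label{main}
Let $p$ be odd and let $V$ be any irreducible representation of $G$.
\begin{enumerate}
\item Restriction identifies $\Hom_H(V,\chi)$ with the space of families $(\lambda_x)_{x\in\B^\theta}$ of linear forms $\lambda_x:V_x\to\C$ such that
\[
\lambda_{hx}(hv)=\chi(h)\lambda_x(v)\quad(h\in H),\qquad
\lambda_y=\lambda_x|V_y\quad\text{for all $y\in\B^\theta$ near $x$}.
\]
\item If $x\in\B^\theta$ and $\sigma\in\mathcal P_x$, then $\dim\sigma^{K_x^\theta}=1$ and $\sigma\circ\theta\simeq\tilde\sigma$. Moreover,
\[
\Hom_{H_x}(V_x,\chi)=\bigoplus_{\sigma\in H_x\backslash\mathcal P_x}\Hom_{H_\sigma}(m_\sigma(V),\chi).
\]
\item A family as in \textup{(1)} is determined by its members at finitely many points, which depend only on $G$, $\theta$ and the depth of $V$.
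\end{enumerate}
\end{theorem}

Thus every nonzero invariant form has a test vector in a $\theta$-self-dual polystable representation at a fixed point. In particular, if $V$ is distinguished then $V$ and $\tilde V\circ\theta$ contain a common polystable representation. This is the pro-$p$ part of the symmetry discussed in \cite[Remark 5.29]{HM}.

\begin{theorem}\label{cusp}
Let $p$ be odd, let $V$ be irreducible, and let $\lambda\in\Hom_H(V,\chi)$. The following are equivalent.
\begin{enumerate}
\item $\lambda$ is relatively cuspidal, that is, every function $g\mapsto\lambda(gv)$ has compact support modulo $HZ$.
\item $\lambda$ vanishes on $V_y$ whenever $\theta y\ne y$.
\item For every $x\in\B^\theta$ and every proper parabolic subgroup $P=MN$ that is opposite to $\theta P$ at $x$, the form $\lambda$ vanishes on $V_x^{N\cap G_x}$.
\end{enumerate}
\end{theorem}

Condition (2) says that the coefficient of a vector in $V_x$ is supported on the finitely many double cosets $HgG_x$ with $gx\in\B^\theta$. For $G\times G$ with the involution that switches the factors, this becomes the statement that a supercuspidal representation has a coefficient supported in a subgroup that is compact modulo $Z$. Condition (3) is the usual cuspidality condition, imposed on finite symmetric spaces. The two theorems together describe the relatively cuspidal forms on $V$ as the compatible families of such finite cusp forms.

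\begin{theorem}\label{formula}
Let $p$ be odd and let $V$ be any irreducible supercuspidal representation of $G$. The points $x$ with $V_x\ne0$ form a single $G$-orbit $\mathcal O$, and
\[
\dim\Hom_H(V,\chi)=\sum_{x\in H\backslash(\mathcal O\cap\B^\theta)}\ \sum_{\sigma\in H_x\backslash\mathcal P_x}\dim\Hom_{H_\sigma}(m_\sigma(V),\chi).
\]
Only finitely many terms are nonzero.
\end{theorem}

As in \cite{HM}, we do not evaluate the multiplicities for finite groups that remain. We also do not list the polystable representations or compare them with Yu's data. Sections 3 and 4 hold for all $p$, but the three theorems above are proved only for odd $p$.

\subsection{Earlier work}
Theorem \ref{formula} is the counterpart of \cite[Theorem 5.26]{HM}, which was refined in \cite{HL} and applied to regular supercuspidal representations in \cite{Zh}. Yu's construction is exhaustive when $G$ is tame and $p$ does not divide the order of the Weyl group \cite{Kim,Fi}. Outside the tame range, $\theta$-self-dual types have been found for particular involutions of general linear groups by means of the theory of \cite{BK}; see \cite{AKMSS,Se}. Broussous and Court\`es \cite{BC} used the building to study distinction of the Steinberg representation. Families of relatively cuspidal representations are constructed in \cite{KT,Mu}.

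To put Theorem \ref{formula} in closed form we need inducing data for all supercuspidal representations, and we obtain them in Section 6. In the literature, compact induction is known in the tame range, for general linear and classical groups \cite{BK,St}, and in relative rank one \cite{W}. The general case is stated as a conjecture in \cite{JW}.

Several of our tools have known sources. Lemma \ref{iwa} belongs to the theory of Dat \cite{Dat} and Crisp--Meir--Onn \cite{CMO}. The notion of complete reducibility and the geometric part of Proposition \ref{cr} follow Serre \cite{Ser}. The minimization in Theorem \ref{exist} is modeled on Moy--Prasad \cite{MP}, and Lemma \ref{wall} on Howlett--Lehrer \cite{HoL}. Corollary \ref{consistent} and Proposition \ref{glue} are in the spirit of \cite{SS,MS}; systems of this kind for tame groups appear in \cite{DF}. The idea of comparing $y$ with $\theta y$ comes from \cite[\S5.2]{HM}.

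\subsection{Synopsis of the main proof}
Since $K_x$ centralizes $G_{x,t}/G_{x,t+}$, complete reducibility of $\Sigma_s(\sigma)$ for $s>t$ forces $\Sigma_t(\sigma)$ to be convex. This allows a descent on $t$, which shows that every nonzero representation contains a polystable one (Section 3).

Next we prove a rigidity property. If a representation of $K_z$ intertwines with polystable representations at two points on either side of $z$, then it is itself polystable. We deduce that $V$ can be reconstructed from the spaces $V_x$. We also show that polystable vectors survive in Jacquet modules (Section 4).

The involution enters in Section 5. Let $z$ be the midpoint of $[y,\theta y]$, and let $e_x$ denote the projection onto $V_x$. A distinguished representation of $K_z$ is $\theta$-self-dual. So if it intertwines with a polystable representation at $y$, it also intertwines with one at $\theta y$. Rigidity then gives
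\[
\lambda(v)=\lambda(e_zv)\qquad(v\in V_y).
\]
This formula determines $\lambda$ from its values at fixed points, and it also extends any compatible family from $\B^\theta$ to $\B$. If $\lambda$ is nonzero on $V_y$ for a single point $y\notin\B^\theta$, the result on Jacquet modules propagates this along a ray to infinity. That gives Theorem \ref{cusp}.

\section{Algebraic background}

\subsection{Buildings and Moy--Prasad filtrations}
In the notation $P=MN$, the group $N$ is the unipotent radical, and $P^-=MN^-$ is the opposite parabolic subgroup. A Levi subgroup $M$ \emph{passes through} $x$ if $x$ lies in the apartment of a maximal split torus of $M$. Let $A_M$ be the split center of $M$, and put $\fa_M=X_*(A_M/A_G)\otimes\mathbb R$. Then $x+\fa_M$ is a flat in $\B$. The ray $x+u\nu$, where $\nu\in\fa_M$ and $u\geq 0$, determines the parabolic subgroup $P_\nu$ whose radical has the roots positive on $\nu$.

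We use the Moy--Prasad filtrations built from the minimal congruent filtration of tori. They have the following properties for every $G$; see \cite[\S6.4, \S7.4]{BT}, \cite{Y2} and \cite[Ch.~13]{KP}. For the space of directions in (B4), see \cite{KL}.

\begin{itemize}
\item[(B1)] For $t>0$, the $G_{x,t}$ are open normal pro-$p$ subgroups of $G_x$ with trivial intersection. They form a decreasing, left-continuous step function of $t$, and are compatible with $F$-automorphisms of $G$. We have $[K_x,G_{x,t}]\subset G_{x,t+}$.

\item[(B2)] Let $x$ lie in the apartment of $S$, and let $t>0$. Then $G_{x,t}$ is the product, in any order, of a subgroup of $Z_G(S)$ independent of $x$ and of its intersections with the root groups. These intersections are generated by the affine root groups $U_\psi$ with $\psi(x)\ge t$. The case $t=0$ of this description gives $N\cap G_x$.

In particular, $G_{x,t}$ has an Iwahori decomposition for every Levi subgroup through $x$. Suppose $P_\nu=MN$, where $M$ is the centralizer of $\nu$, and let $y=x+u\nu$. As $u$ grows, $M\cap G_{y,t}$ is constant, $N^-\cap G_{y,t}$ decreases, and $N\cap G_{y,t}$ increases to $N$. More precisely, $N\cap G_{x,t}\subset G_{y,t+cu}$ for $t\ge0$, where $c>0$ is the least value on $\nu$ of a root of $N$.

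\item[(B3)] For $y$ near $x$ we have $K_x\subset K_y\subset G_{y,0}\subset G_{x,0}$, and every apartment containing $y$ contains $x$. Every parabolic subgroup $P=MN$ has Levi components through $x$, and $N\cap G_x$ permutes them transitively.

\item[(B4)] The space of directions at $x$ is CAT(1). Any two directions are tangent to a common apartment through $x$. A direction determines the parabolic subgroup of a ray in that direction up to $K_x$-conjugacy. Two rays with antipodal directions form a line in an apartment, so their parabolic subgroups are opposite at $x$.
\end{itemize}

We give a Levi subgroup $M$ through $x$ the filtration $M\cap G_{x,t}$. It has the same properties, so our results apply to $M$.

For $M$ through $x$, the directions of the vectors $\nu\in\fa_M$ form a round sphere $\Sph_M$. If $P=MN$, those with $P_\nu=P$ form an open subset $c(P)$ of $\Sph_M$. As a set of directions at $x$, it depends only on the $K_x$-conjugacy class of $P$.

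We write $e_C$ for averaging over a compact group $C$, and $e_\sigma$ for the projection onto the $\sigma$-isotypic component $V^\sigma$. Representations of two groups \emph{intertwine} if they share a constituent on the intersection.

\subsection{Iwahori decompositions}
Let $M$ pass through $x$. Let $J$ be a group $G_{x,t}$, $t\ge0$, that has an Iwahori decomposition for every parabolic subgroup with Levi component $M$. This is automatic for $t>0$. Fix $P=MN$ and put $J^+=J\cap N$, $J^0=J\cap M$ and $J^-=J\cap N^-$. An irreducible representation $\tau$ of $J$ \emph{splits along $M$} if $\tau^{J^+}$ and $\tau^{J^-}$ are both nonzero.

\begin{lemma}\label{iwa}
\begin{enumerate}
\item The map $\tau\mapsto\tau^{J^+}$ is a bijection from the split representations to the irreducible representations of $J^0$. We call $\tau^{J^+}$ the \emph{$M$-part} of $\tau$. The $J^-$-translates of $\tau^{J^+}$ span $\tau$, and $e_{J^-}:\tau^{J^+}\to\tau^{J^-}$ is bijective.
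\item Splitting and the $M$-part do not depend on $P$.
\item Let $V$ be a representation of $J$ and let $E\subset V^{J^-}$ be an irreducible $J^0$-subspace. Then $e_{J^+}E$ is zero or generates one copy of the split representation with $M$-part $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work in a finite quotient $J/G_{x,s}$. Since $J=J^-J^0J^+$, Mackey's formula gives
\[
\Hom_J(\ind_{J^0J^+}^J\beta,\ \ind_{J^0J^-}^J\beta')=\Hom_{J^0}(\beta,\beta').
\]
So for irreducible $\beta$ and $\beta'$, the two induced representations are disjoint if $\beta\not\simeq\beta'$. If $\beta\simeq\beta'$, they share exactly one constituent, which has multiplicity one in each. This gives the bijection, and also (3). The decomposition of $J$ shows that the $J^-$-translates of $\tau^{J^+}$ span $\tau$, so $e_{J^-}\tau^{J^+}=\tau^{J^-}$.

If $P'=MN'$, then $J\cap N'=(J^-\cap N')(J^+\cap N')$. Hence
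\begin{equation}\label{sandwich}
e_{J^-}e_{J^+}=e_{J^-}\,e_{J\cap N'}\,e_{J^+}.
\end{equation}
So $e_{J\cap N'}$ is nonzero on $\tau^{J^+}$ for every $P'$, which proves (2).
\end{proof}

The next lemma is the only place where the commutator relation in (B1) is used.

\begin{lemma}\label{comm}
Let $\sigma$ be an irreducible representation of $K=K_x$, and let $P=MN$ with $M$ through $x$. Let $t>0$, let $I$ be $G_{x,t}$ or $G_{x,t+}$, and put $C=M\cap G_{x,t}$. Suppose that $\sigma^{N\cap I}$ and $\sigma^{N^-\cap I}$ are nonzero.
\begin{enumerate}
\item If $W\ne0$ is a $(P\cap K)$-stable subspace of $\sigma^{N\cap I}$, then $e_{N'\cap I}W\ne0$ for every parabolic subgroup $MN'$.
\item All nonzero $(M\cap K)$-stable subspaces of $\sigma^{N\cap I}$ or of $\sigma^{N^-\cap I}$ have the same set of irreducible $C$-constituents.
\end{enumerate}
\end{lemma}

\begin{proof}
For $W$ as in (1), the $(N^-\cap K)$-translates of $W$ span $\sigma$. Therefore
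\[
\sigma^{N^-\cap I}=\sum_{n\in N^-\cap K}n\,e_{N^-\cap I}W.
\]
So $e_{N^-\cap I}W\ne0$, and (1) follows from \eqref{sandwich}.

We have $[N^-\cap K,C]\subset N^-\cap I$. So each operator $n\,e_{N^-\cap I}$ in the sum commutes with $C$, and every $C$-constituent of $\sigma^{N^-\cap I}$ occurs in $W$. This remains true if $W$ is only $(M\cap K)$-stable. Indeed, $N\cap K$ commutes with $C$ on $\sigma^{N\cap I}$, so passing to the span of $(N\cap K)W$ adds no new constituents. The same holds with $P$ and $P^-$ exchanged, and (2) follows.
\end{proof}

\subsection{$\theta$-stable subgroups}
For odd $p$, every element of a pro-$p$ group has a unique square root. The following consequence is well known; compare \cite[\S\S2.2--2.3]{HM}.

\begin{lemma}\label{gelfand}
Let $p$ be odd, and let $\theta$ be a continuous automorphism of a pro-$p$ group $A$ with $\theta^2=1$. If $\tau$ is irreducible and $\tau^{A^\theta}\ne0$, then $\dim\tau^{A^\theta}=1$ and $\tau\circ\theta\simeq\tilde\tau$.
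\end{lemma}

\begin{proof}
For $a\in A$, let $s$ be the square root of $\theta(a)^{-1}a$. Then $\theta(s)=s^{-1}$ and $as^{-1}\in A^\theta$. So the anti-involution $a\mapsto\theta(a)^{-1}$ preserves every $A^\theta$-double coset, and Gelfand's lemma gives multiplicity one. The spherical function of $\tau$ is invariant under this anti-involution, so it is also a coefficient of $\tilde\tau\circ\theta$.
\end{proof}

\section{Polystable representations}

The goal of this section is Theorem \ref{exist}, which says that every nonzero representation of $G$ contains a polystable representation.

\subsection{Complete reducibility}
Fix an irreducible representation $\sigma$ of $K=K_x$ and write $\Sigma_t=\Sigma_t(\sigma)$. Define $\Sigma_{t+}$ in the same way, using $G_{x,t+}$. The set $\Sigma_t$ increases with $t$. It is stable under $K$-conjugation and under enlarging $P$. So it makes sense to say that a direction at $x$ lies in $\Sigma_t$.

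A Levi subgroup $M$ through $x$ is \emph{$t$-splitting} if every parabolic subgroup containing $M$ lies in $\Sigma_t$. By Lemma \ref{comm}(1), it suffices that one opposite pair with Levi component $M$ lie in $\Sigma_t$.

\begin{proposition}\label{cr}
Let $t>0$, and suppose that $\sigma$ is $s$-semisimple for all $s\ge t$. Then any two members of $\Sigma_t$ have $K$-conjugates that contain a common $t$-splitting Levi subgroup. In particular, every member of $\Sigma_t$ has a $t$-splitting Levi component, and every direction in $\Sigma_t$ has an antipode in $\Sigma_t$.
\end{proposition}

We need one auxiliary lemma.

\begin{lemma}\label{proj}
Let $L$ be $s$-splitting and put $I=G_{x,s}$. Let $Q_i=M_iN_i$, $i=1,2$, be parabolic subgroups with $M_i\supset L$. If $W\ne0$ is a $(Q_2\cap K)$-stable subspace of $\sigma^{N_2\cap I}$, then $e_{N_1\cap I}W\ne0$.
\end{lemma}

\begin{proof}
Choose parabolic subgroups $LU_i\subset Q_i$. The space $\sigma^{N_2\cap I}$ has nonzero vectors fixed by $U_2\cap M_2\cap I$. By Lemma \ref{comm}(2), so does $W$. Hence $W'=W^{U_2\cap I}$ is nonzero, and it is stable under $LU_2\cap K$. Lemma \ref{comm}(1) gives $e_{U_1\cap I}W'\ne0$. Since $N_1\subset U_1$, the lemma follows.
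\end{proof}

\begin{proof}[Proof of Proposition \ref{cr}]
For large $t$, every parabolic subgroup lies in $\Sigma_t$, and the claim follows from (B4). By descending induction on the jumps of the filtration, we may assume the claim for $\Sigma_{t+}$. We may also assume that $\Sigma_t\neq\{G\}$.

\emph{Step 1: convexity.} Let $Q_1,Q_2\in\Sigma_t$, with $Q_1$ minimal. After conjugating them by elements of $K$, we may assume that both contain a Levi subgroup $L$ that is splitting at level $t+$. Write $Q_i=M_iN_i$ with $M_i\supset L$, and put $I=G_{x,t+}$.

By Lemma \ref{proj}, the space $e_{N_1\cap I}\,\sigma^{N_2\cap G_{x,t}}$ is nonzero. Its vectors are fixed by $D=M_1\cap N_2\cap G_{x,t}$. Apply Lemma \ref{comm}(2) with $C=M_1\cap G_{x,t}$. It shows that the subspace $\sigma^{N_1\cap G_{x,t}}$ of $\sigma^{N_1\cap I}$ also has nonzero $D$-fixed vectors. So the parabolic subgroup $(Q_1\cap Q_2)N_1$, whose radical is $(M_1\cap N_2)N_1$, lies in $\Sigma_t$. By minimality it equals $Q_1$. Hence $M_1\subset Q_2$, and $c(Q_2)\subset\Sph_{M_1}$. Since $c(Q_1)$ is open in $\Sph_{M_1}$, we have proved the following.
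\begin{itemize}
\item[$(*)$] Let $P$ be minimal in $\Sigma_t$, let $\eta\in c(P)$, and let $\xi$ be a direction in $\Sigma_t$ with $0<d(\eta,\xi)<\pi$. Then the geodesic from $\eta$ to $\xi$ begins with a segment in $c(P)$.
\end{itemize}

\emph{Step 2: antipodes.} Let $P$ be minimal in $\Sigma_t$ with a $t$-splitting Levi component $L$. Such a $P$ exists by hypothesis. Let $\eta\in c(P)$, and let $\xi$ be any direction in $\Sigma_t$. We claim that $\xi$ has an antipode $\xi^-\in\Sph_L$ such that $\eta$ lies on a geodesic from $\xi$ to $\xi^-$.

This is clear if $d(\xi,\eta)$ is $0$ or $\pi$. Otherwise, by $(*)$, the geodesic from $\xi$ to $\eta$ ends with a segment in $\Sph_L$. Prolong it along a great circle of $\Sph_L$ to total length $\pi$. A local geodesic of length at most $\pi$ in a CAT(1) space is a geodesic \cite[II.1.4]{BH}, and the claim follows.

All of $\Sph_L$ lies in $\Sigma_t$. By (B4), every member of $\Sigma_t$ therefore has a $t$-splitting Levi component. So the claim holds for every minimal $P$.

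\emph{Step 3: common Levi subgroups.} It suffices to treat two minimal members $P_1$ and $P_2$. Take $\xi\in c(P_1)$ and $\eta\in c(P_2)$, and let $\xi^-$ be as in Step 2. A parabolic subgroup in the direction $\xi^-$ meets $P_1$ in a $t$-splitting Levi subgroup $L_1$, and $\xi,\xi^-\in\Sph_{L_1}$.

Suppose $\eta\ne\xi,\xi^-$. By $(*)$, the geodesic from $\xi$ through $\eta$ to $\xi^-$ begins in $\Sph_{L_1}$. Geodesics of length less than $\pi$ are unique, so it stays in $\Sph_{L_1}$. In all cases, then, $\eta\in\Sph_{L_1}$. Hence a $K$-conjugate of $P_2$ contains $L_1$.
\end{proof}

\subsection{Levi subgroups}

\begin{lemma}\label{levi}
Let $M$ be $t$-splitting for $\sigma$, let $P=MN$, and let $\beta$ be an irreducible $(M\cap K)$-subspace of $\sigma^{N\cap G_{x,t}}$.
\begin{enumerate}
\item If $\beta$ is $t$-semisimple, then so is $\sigma$.
\item If $\sigma$ is $s$-semisimple for all $s\geq t$, then $\beta$ is $t$-semisimple.
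\end{enumerate}
In particular, a representation of $K_x$ that splits along $M$ is polystable if and only if its $M$-part is polystable.
\end{lemma}

\begin{proof}
For a parabolic subgroup $R$ of $M$, Lemma \ref{comm}(2) gives
\[
R\in\Sigma_t(\beta)\iff RN\in\Sigma_t(\sigma)\iff RN^-\in\Sigma_t(\sigma).
\]
If $R$ is minimal in $\Sigma_t(\beta)$ and is opposite at $x$ to $R^-\in\Sigma_t(\beta)$, then $RN$ is minimal in $\Sigma_t(\sigma)$ and is opposite at $x$ to $R^-N^-$. This proves (1).

For (2), let $R$ be minimal in $\Sigma_t(\beta)$. By Proposition \ref{cr}, $RN$ has a $t$-splitting Levi component $L$. By (B3), there is $n\in N\cap G_x$ with $n^{-1}Ln\subset M$. Let $R^-$ be the parabolic subgroup of $M$ that is opposite to $R$ with respect to $n^{-1}Ln$. The group $R^-N$ contains $n$, so it contains $L$ and lies in $\Sigma_t(\sigma)$. Thus $R^-\in\Sigma_t(\beta)$, and $R^-$ is opposite to $R$ at $x$.
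\end{proof}

\subsection{Existence}

\begin{lemma}\label{special}
Suppose that $s>0$ is not the value at $x$ of an affine root. If $y$ is close enough to $x$ and $\sigma'$ is an $s$-semisimple representation of $K_y$, then the constituents of $\sigma'|K_x$ are $s$-semisimple.
\end{lemma}

\begin{proof}
For $y$ close to $x$ we have $G_{y,s}=G_{x,s}$; call this group $I$. Let $P=MN$ be minimal in $\Sigma_s(\sigma')$, with $M$ an $s$-splitting Levi subgroup through $y$. Then $M$ passes through $x$. By Lemma \ref{comm}(1), the operator $e_{N^-\cap I}e_{N\cap I}$ is nonzero on $\sigma'$, hence on some $K_x$-constituent $\sigma$. Since $\Sigma_s(\sigma)\subset\Sigma_s(\sigma')$, this $\sigma$ is $s$-semisimple. The other constituents are conjugate to it under $K_y\subset G_x$.
\end{proof}

\begin{theorem}\label{exist}
Let $V$ be a representation of $G$ that has a nonzero $G_{x,r+}$-fixed vector for some $x$ and some $r\ge0$. Then $V$ contains a polystable representation of some $K_y$ that is trivial on $G_{y,r+}$.
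\end{theorem}

\begin{proof}
Let $T$ be the set of $t\in[0,r]$ for which $V$ contains an irreducible representation $\sigma$ of some $K_x$ that is trivial on $G_{x,r+}$ and $s$-semisimple for all $s>t$. Then $r\in T$. We must show that $0\in T$.

We first show that $t=\inf T$ belongs to $T$. Take pairs $(x_n,\sigma_n)$ for a sequence in $T$ tending to $t$. After conjugating and passing to a subsequence, we may assume that $x_n\to x$. For large $n$ we have $K_x\subset K_{x_n}$ and $G_{x,r+}\subset G_{x_n,r+}$. Since $K_x/G_{x,r+}$ is finite, we may assume that the $\sigma_n$ have a common $K_x$-constituent $\sigma$. By Lemma \ref{special}, $\sigma$ is $s$-semisimple for all $s>t$ outside a discrete set. By left continuity, this holds for all $s>t$.

Now suppose $t>0$. Let $P$ be minimal in $\Sigma_t(\sigma)$. By Proposition \ref{cr}, we can write $P=MN$ with $M$ splitting at level $t+$. Let $\beta$ be an irreducible $(M\cap K_x)$-subspace of $\sigma^{N\cap G_{x,t}}$. By Lemma \ref{levi}(2), $\beta$ is $s$-semisimple for $s>t$. By minimality of $P$, we have $\Sigma_t(\beta)=\{M\}$. So $\beta$ is $s$-semisimple for all $s>t-\delta$, if $\delta>0$ is small.

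Let $y=x+\epsilon\nu$, where $\nu\in\fa_M$, $P_\nu=P$, and $\epsilon>0$ is small. If $\delta$ is small compared with $\epsilon$, then (B2) gives
\[
N\cap G_{y,s}\subset G_{x,t},\qquad N^-\cap G_{y,s}\subset G_{x,t+}\qquad(s>t-\delta).
\]
Choose an irreducible $K_y$-subrepresentation $\sigma'$ of $V$ that contains a copy of $\sigma$. For $s>t-\delta$, the inclusions show that $M$ is $s$-splitting for $\sigma'$ and that $\beta\subset\sigma'^{\,N\cap G_{y,s}}$. By Lemma \ref{levi}(1), $\sigma'$ is $s$-semisimple.

Finally, $G_{y,r+}\subset(N\cap G_{x,r})G_{x,r+}$, and this group fixes $\beta$ because $t\le r$. So $\sigma'$ is trivial on the normal subgroup $G_{y,r+}$. Hence $t-\delta\in T$, a contradiction.
\end{proof}

\section{Further properties of polystable representations}

In any representation $V$ of $G$, let $e_x$ be the $K_x$-equivariant projection onto $V_x$. Polystability is preserved by $F$-automorphisms of $G$ and by passage to the contragredient. In particular, $e_x$ commutes with $G_x$.

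\subsection{Intertwining along geodesics}

\begin{proposition}\label{rigid}
Let $x\ne y$ and $z\in[x,y]$. Let $\sigma_x$ and $\sigma_y$ be polystable representations of $K_x$ and $K_y$. Let $\tau$ be an irreducible representation of $K_z$ that intertwines with both. Then there is a line through $x$ and $y$, with ends $P=MN$ and $P^-$, such that $\sigma_x$, $\tau$ and $\sigma_y$ split along $M$ and have the same $M$-part.

In particular, $\tau$ is polystable. Moreover, if $\sigma_x$ is trivial on $G_{x,r+}$, then $\sigma_y$ is trivial on $G_{y,r+}$.
\end{proposition}

\begin{proof}
We begin with a general observation. Let $a$ and $b$ lie on a line whose end beyond $b$ is $P=MN$. Let $\tau_a$ and $\tau_b$ be irreducible representations of $K_a$ and $K_b$, and let $\phi:\tau_b\to\tau_a$ be a nonzero $(K_a\cap K_b)$-map. Suppose that $W=\tau_b^{N\cap G_{b,t+}}$ is nonzero. Since $W$ is $(P\cap K_b)$-stable, its translates by $N^-\cap K_b\subset K_a$ span $\tau_b$. So $\phi(W)\ne0$. By (B2), there is a constant $c>0$, depending only on the line, such that
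\begin{equation}\label{mono}
P\in\Sigma_{t+}(\tau_b)\ \Longrightarrow\ P\in\Sigma_{t'+}(\tau_a),\qquad t'=\max(0,\,t-c\,d(a,b)).
\end{equation}

Let $d_x$ be the least $t\ge0$ such that the direction from $x$ to $y$ lies in $\Sigma_{t+}(\sigma_x)$, and define $d_y$ symmetrically. By Proposition \ref{cr}, we can prolong $[x,y]$ to a line whose end $P$ beyond $y$ lies in $\Sigma_{d_y+}(\sigma_y)$ and whose end $P^-$ beyond $x$ lies in $\Sigma_{d_x+}(\sigma_x)$. Applying \eqref{mono} twice in each direction gives
\[
d_x\le\max(0,\,d_y-c\,d(x,y)),\qquad d_y\le\max(0,\,d_x-c\,d(x,y)).
\]
Hence $d_x=d_y=0$. By \eqref{mono}, all three representations split along $M$. The observation with $t=0$ shows that the intertwining maps are nonzero on the $M$-parts, so the $M$-parts are isomorphic. By Lemma \ref{levi}, $\tau$ is polystable.

Suppose that $\sigma_x$ is trivial on $G_{x,r+}$, and put $J=G_{y,r+}$. A nonzero vector $v\in\sigma_y^{N^-\cap K_y}$ is then fixed by $P^-\cap J$, and $e_{N\cap J}v\ne0$. By Lemma \ref{iwa}(3), $e_{N\cap J}v$ generates the trivial representation of $J$. As $J$ is normal, $\sigma_y$ is trivial on $J$.
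\end{proof}

\begin{corollary}\label{consistent}
\begin{enumerate}
\item In every representation of $G$, we have $e_xe_ze_y=e_xe_y$ for $z\in[x,y]$.
\item Let $V$ be irreducible, of depth at most $r$. Then $V=\sum_xV_x$. Each $V_x$ is fixed by $G_{x,r+}$, and so is finite-dimensional.
\item There is a $G$-equivariant family of open balls $\U_x$ centered at the points $x$, depending only on $r$, such that \textup{(B3)} holds and $V_y\subset V_x$ for $y\in\U_x$ and $V$ as in \textup{(2)}.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{rigid}, $e_xe_\tau e_y=0$ for every irreducible representation $\tau$ of $K_z$ that is not polystable. This gives (1).

By Theorem \ref{exist}, $V$ contains a polystable $\sigma$ that is trivial on $G_{x,r+}$. It generates $V$. So every polystable representation in $V$ intertwines with a $G$-conjugate of $\sigma$, and (2) follows from Proposition \ref{rigid} and admissibility.

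For (3), we have $G_{x,r+}\subset G_{y,r+}$ for $y$ near $x$. Only finitely many of the groups $G_{x,s}$ contain $G_{x,r+}$. Apply Lemma \ref{special} to one value of $s$ for each of them.
\end{proof}

\subsection{Reconstruction}

\begin{proposition}\label{glue}
Let $V$ be irreducible. Let $(\lambda_x)_{x\in\B}$ be linear forms on the spaces $V_x$ such that, for each $x$, we have $\lambda_y=\lambda_x|V_y$ for all $y$ near $x$. Then there is a unique linear form on $V$ that restricts to $\lambda_x$ for all $x$.
\end{proposition}

\begin{proof}
Uniqueness is clear. Let $y\in\U_x$ and $v\in V_y$. For $z\in[x,y]$ we have $e_zv=e_xe_ze_yv=v$. The function $z\mapsto\lambda_z(v)$ is locally constant on $[x,y]$, so $\lambda_y(v)=\lambda_x(v)$.

Let $\mathcal C$ be the quotient of $\bigoplus_xV_x$ obtained by identifying $V_y$ with its image in $V_x$ whenever $y\in\U_x$. It is a smooth representation of $G$, and the family $(\lambda_x)$ defines a linear form on it. It suffices to show that the surjection $\mathcal C\to V$ is injective.

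Write $[y,v]$ for the class of $v\in V_y$. We claim that $e_x[y,v]=[x,e_xv]$ for all $x$. If $y\in\U_x$, this holds because $[y,v]=[x,v]$. If $x\in\U_y$, it holds because $K_x\subset G_y$. In general, subdivide $[x,y]$ by points $x=z_0,z_1,\dots,z_n=y$ so that each consecutive pair is related in one of these two ways. The claim then follows from the identity $e_xe_y=e_{z_0}e_{z_1}\cdots e_{z_n}$, which holds on both $\mathcal C$ and $V$.

Thus $e_x\mathcal C$ injects into $V$ for every $x$. The kernel of $\mathcal C\to V$ contains no polystable representation, so it is zero by Theorem \ref{exist}.
\end{proof}

\subsection{Jacquet modules}
The main result of this subsection is the following.

\begin{proposition}\label{jacquet}
For every representation $V$ of $G$, every $x\in\B$ and every $P=MN$, the map from $V$ to its Jacquet module $V_N$ is injective on $V_x^{N\cap G_x}$.
\end{proposition}

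Four lemmas precede the proof.

\begin{lemma}\label{push}
Let $P=P_\nu=MN$, where $M$ passes through $x$ and $\nu\in\fa_M$. Let $y=x+u\nu$ with $u>0$. Then $e_{N\cap K_y}$ maps $V_x^{N\cap G_x}$ into a sum of polystable representations of $K_y$ that split along $M$. For small $u$ it acts as the identity on $V_x^{N\cap G_x}$.
\end{lemma}

\begin{proof}
For small $u$ we have $K_y=(N^-\cap K_x)(M\cap K_x)(N\cap G_x)$. Let $\tau$ be an irreducible constituent of the $K_y$-span of $V_x^{N\cap G_x}$. Then $\tau^{N\cap K_y}\ne0$. So $\tau$ has a polystable $K_x$-constituent $\sigma$ with $P\in\Sigma_{0+}(\sigma)$. By Proposition \ref{cr}, $\sigma$ splits along some Levi component of $P$ through $x$. After conjugating $\sigma$ by an element of $N\cap G_x\subset K_y$, we may assume that this component is $M$. Since $N^-\cap K_y=N^-\cap K_x$, the representation $\tau$ splits along $M$ and has the same $M$-part as $\sigma$. By Lemma \ref{levi}, it is polystable.

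Now let $Y$ be a copy of such a $\tau$, and let $y'$ lie farther along the ray. Put $E=Y^{N^-\cap K_y}$. Then $E$ is fixed by $N^-\cap K_{y'}$, and $e_{N\cap K_{y'}}Y=e_{N\cap K_{y'}}E$. Apply Lemmas \ref{iwa}(3) and \ref{levi}.
\end{proof}

A representation of a group between $K_x$ and $G_x$ will be called polystable if all its $K_x$-constituents are polystable.

\begin{lemma}\label{zero}
Let $x\ne y$, and let $\rho$ and $\rho'$ be polystable representations of $G_{x,0}$ and $K_y$ that intertwine. Then $\rho^{N\cap G_x}\ne0$ for a parabolic subgroup $P=MN$ in the direction from $x$ to $y$.
\end{lemma}

\begin{proof}
We may assume that $\rho'$ is irreducible. Let $\phi:\rho'\to\rho$ be a nonzero $(K_y\cap G_{x,0})$-map. Then $\rho'$ intertwines with a $K_x$-constituent of $\rho$. Take the line given by Proposition \ref{rigid} with $z=x$, and let $P$ be its end beyond $y$. The translates of $\rho'^{\,N\cap K_y}$ by $N^-\cap K_y\subset K_x$ span $\rho'$, so $\phi$ is nonzero on $\rho'^{\,N\cap K_y}$. The image is fixed by $N\cap G_x$, because this group lies in $K_y\cap G_{x,0}$.
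\end{proof}

For the next two lemmas, let $L$ be a Levi subgroup through $x$, and put $\mathcal A=x+\fa_L$. Let $L_0$ be the parahoric subgroup of $L$ at $x$. The \emph{walls} of $\mathcal A$ are the zero sets of the affine roots that are not constant on $\mathcal A$. A point $z\in\mathcal A$ is \emph{regular} if it lies on no wall. In that case
\[
G_{z,0}=(U^-\cap K_z)\,L_0\,(U\cap K_z)
\]
for every parabolic subgroup $LU$.

Let $\gamma$ be an irreducible polystable representation of $L_0$. Assume that $\gamma$ is \emph{cuspidal}, meaning that $\gamma^{U'\cap L_0}=0$ for the radical $U'$ of every proper parabolic subgroup of $L$. For regular $z$, let $\rho_z$ be the split representation of $G_{z,0}$ with $L$-part $\gamma$. Its $K_z$-constituents are conjugate under $L_0$, so they all split along $L$. By Lemma \ref{levi}, $\rho_z$ is polystable.

\begin{lemma}\label{dir}
Let $z$ be regular and let $Q=MN$ be a parabolic subgroup. If $\rho_z^{N\cap G_z}\ne0$, then $c(Q)\subset\Sph_L$ as sets of directions at $z$.
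\end{lemma}

\begin{proof}
Put $W=\rho_z^{N\cap G_z}$, and fix $P=LU$. Choose an irreducible $K_z$-quotient $\sigma$ of $\rho_z$ in which $W$ has nonzero image. Then $P,Q\in\Sigma_{0+}(\sigma)$. By Proposition \ref{cr}, we may replace $Q$ by a $K_z$-conjugate so that $P$ and $Q$ contain a common Levi subgroup $L_1$ along which $\sigma$ splits. Since $U\cap G_z\subset K_z$, we may also assume that $L_1\subset L$.

Lemma \ref{proj} now gives $e_{U\cap K_z}W\ne0$. This is a subspace of $\gamma$ fixed by $N\cap L_0$. By cuspidality, $N\cap L=1$, and so $L\subset Q$.
\end{proof}

\begin{lemma}\label{wall}
Let $w\in\mathcal A$ lie on exactly one wall, and let $w_\pm$ be nearby regular points on its two sides. Let $P=LU$ satisfy $U\cap G_w\subset K_{w_+}$. If $Y$ is a copy of $\rho_{w_-}$ in a representation $V$ of $G_{w,0}$, then $e_{U\cap G_w}Y\ne0$.
\end{lemma}

\begin{proof}
Put $U_0=U\cap G_w=U\cap K_{w_+}$ and $U_1=U\cap K_w=U\cap K_{w_-}$. The space $E=Y^{U^-\cap G_w}$ is a copy of $\gamma$, and its $U_1$-translates span $Y$. It is fixed by $U^-\cap K_{w_+}$. By Lemma \ref{iwa}, $e_{U_0}Y\ne0$ if and only if $Y$ has nonzero projection to the $\rho_{w_+}$-isotypic part of $V$. This condition does not involve $P$, so we are free to choose $P$.

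Let $M_1\supset L$ be the Levi subgroup for which $\fa_{M_1}$ is parallel to the wall. Choose $P$ inside a parabolic subgroup $M_1N_1$. No affine root with gradient in $N_1$ vanishes at $w$, so $U_0=(U_0\cap M_1)(N_1\cap K_w)$. We may therefore replace $G$, $V$ and $Y$ by $M_1$, $V^{N_1\cap K_w}$ and $Y^{N_1\cap K_w}$. By Lemma \ref{iwa}, the last space is again irreducible and split, with $L$-part $\gamma$. After this reduction $\mathcal A$ is a line.

Suppose that $e_{U_0}Y=0$. Give the span of $G_{w,0}Y$ an invariant inner product. We claim that $nY\perp Y$ for $n\in U_0\setminus U_1$.

Assume not, and put $y=nw_-$. Then $y\ne w_-$, and $nY$ intertwines with $Y$. By Lemmas \ref{zero} and \ref{dir}, the segment from $w_-$ to $y$ begins along $\mathcal A$. An apartment containing $w_-$ and $y$ also contains $w$, and $d(w,y)=d(w,w_-)$. It follows that $w$ is the midpoint of $[w_-,y]$. So $nP^-n^{-1}$ is opposite to $P^-$ at $w$.

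By (B3), there is $u\in U^-\cap G_w$ such that $g=un$ conjugates $P^-$ to $P$. Then $gE$ is fixed by $U_0$, so $gE\perp Y$. The $K_w$-translates of $gE$ span $gY$, and $K_w$ preserves $Y$. Hence $gY\perp Y$. Since $u\in K_{w_-}$ preserves $Y$, we get $nY\perp Y$ after all. This proves the claim.

For a nonzero vector $v\in Y^{U_1}$, the claim gives
\[
0=\langle e_{U_0}v,v\rangle=[U_0:U_1]^{-1}\langle v,v\rangle ,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jacquet}]
Let $W$ be the kernel of $V_x^{N\cap G_x}\to V_N$. It is stable under $P\cap G_x$. Suppose that $W\ne0$, so that $P\ne G$. Choose a parabolic subgroup $Q=LU\subset P$, with $L$ through $x$, that is minimal subject to $W^{U\cap G_x}\ne0$. Let $E$ be an irreducible $L_0$-subspace of $W^{U\cap G_x}$, and let $\gamma$ be its class. By minimality, $\gamma$ is cuspidal.

Choose $\nu\in\fa_L$ with $P_\nu=Q$ such that the open ray $x+u\nu$, $u>0$, meets the walls one at a time. Almost every $\nu$ with $P_\nu=Q$ has this property. Let $z$ be a point of the open ray close to $x$. By Lemma \ref{push}, the $K_z$-span of $E$ is a sum of polystable representations that split along $L$. This span is $G_{z,0}$-stable. By Lemma \ref{iwa}, it is one copy of $\rho_z$, and by Lemma \ref{levi}, $\gamma$ is polystable.

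Now move along the ray. Suppose that, just before a wall, $E'=e_{U\cap K_{w_-}}E$ is the $L$-part of a copy $Y$ of $\rho_{w_-}$. By Lemma \ref{wall}, the space
\[
e_{U\cap K_{w_+}}E=e_{U\cap K_{w_+}}Y=e_{U\cap K_{w_+}}Y^{U^-\cap K_{w_-}}
\]
is nonzero. By Lemma \ref{iwa}(3), it is the $L$-part of a copy of $\rho_{w_+}$. By induction, $e_{U\cap K_{z'}}E\ne0$ for all regular $z'$ on the ray.

These groups exhaust $U$, so $E$ has nonzero image in $V_U$. But $V_U$ is a quotient of $V_N$, and $E\subset W$. This is a contradiction.
\end{proof}

\section{Distinguished representations}

In this section $p$ is odd and $V$ is irreducible. For $y\in\B$, let $z(y)\in\B^\theta$ be the midpoint of $[y,\theta y]$. The map $y\mapsto z(y)$ is continuous and $H$-equivariant.

We use the theorem of Prasad and Yu \cite{PY}: if a finite group of order prime to $p$ acts on a reductive group by $F$-automorphisms, then its fixed points in the extended building form the building of the identity component of the fixed group. It follows that $H\backslash\B^\theta$ is compact.

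\subsection{The midpoint formula}

\begin{proposition}\label{mid}
Let $y\in\B$ and $z=z(y)$. If $\mu$ is a $K_z^\theta$-invariant linear form on $V$, then $\mu e_y=\mu e_ze_y$.
\end{proposition}

\begin{proof}
We may assume that $\theta y\ne y$. Let $\sigma$ be a polystable representation of $K_y$, and let $\tau$ be an irreducible representation of $K_z$ with $\mu e_\tau e_\sigma\ne0$. We must show that $\tau$ is polystable.

The representation $\tau$ intertwines with $\sigma$, and it has a nonzero $K_z^\theta$-fixed vector. By Lemma \ref{gelfand}, $\tau\simeq\tilde\tau\circ\theta$. Hence $\tau$ also intertwines with $\tilde\sigma\circ\theta$, which is a polystable representation of $K_{\theta y}$. Now apply Proposition \ref{rigid}.
\end{proof}

Let $\lambda\in\Hom_H(V,\chi)$, and let $y_1\in[z(y),y]$. Then $z(y_1)=z(y)$. So Proposition \ref{mid} and Corollary \ref{consistent}(1) give
\begin{equation}\label{inward}
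\lambda e_y=\lambda e_{y_1}e_y .
\end{equation}

\subsection{Proof of Theorem \ref{main}}
The restrictions of a form $\lambda\in\Hom_H(V,\chi)$ clearly satisfy the conditions in (1). If they vanish at all fixed points, then $\lambda$ vanishes on every $V_y$ by Proposition \ref{mid}. Hence $\lambda=0$.

Conversely, let $(\lambda_z)_{z\in\B^\theta}$ be a family as in (1). For every $y\in\B$, define
\[
\lambda_y=\lambda_{z(y)}\,e_{z(y)}|V_y .
\]
This extends the given family, and it is $(H,\chi)$-equivariant.

We check the hypothesis of Proposition \ref{glue}. Fix $y$, and put $z=z(y)$ and $\mu=\lambda_ze_z$. The form $\mu$ transforms by $\chi$ under $H_z$. Let $y'$ be close to $y$, so that $z'=z(y')$ is close to $z$. Then $K_{z'}\subset G_z$, and hence $\mu$ is $K_{z'}^\theta$-invariant. For $v\in V_{y'}\subset V_y$, Proposition \ref{mid} gives
\[
\lambda_y(v)=\mu(v)=\mu(e_{z'}v)=\lambda_z(e_{z'}v)=\lambda_{z'}(e_{z'}v)=\lambda_{y'}(v).
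\]
So the family comes from a unique linear form $\lambda$ on $V$. By uniqueness, $\lambda$ transforms by $\chi$ under $H$. This proves (1).

The first assertion of (2) is Lemma \ref{gelfand}. An element of $\Hom_{H_x}(V_x,\chi)$ factors through the projection onto
\[
V_x^{K_x^\theta}=\bigoplus_{\sigma\in\mathcal P_x}m_\sigma(V).
\]
The group $H_x$ permutes the summands, and the second assertion follows by Frobenius reciprocity.

For (3), choose $x_1,\dots,x_n\in\B^\theta$ such that the $H$-translates of the balls $\U_{x_i}$ cover $\B^\theta$. Every $V_y$ with $y\in\B^\theta$ then lies in an $H$-translate of some $V_{x_i}$. \qed

\subsection{Relatively cuspidal forms}
We first examine a form at a point that is not fixed.

\begin{lemma}\label{line}
Let $\lambda\in\Hom_H(V,\chi)$ be nonzero on $V_y$, where $\theta y\ne y$. Then there is a $\theta$-stable line through $y$ and $\theta y$ whose end $P=MN$ beyond $y$ has the property that $\lambda$ is nonzero on $V_y^{N\cap K_y}$.
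\end{lemma}

\begin{proof}
Choose a polystable $\sigma$ with $\lambda e_\sigma\ne0$, and put $z=z(y)$. As in the proof of Proposition \ref{mid}, some representation of $K_z$ intertwines with both $\sigma$ and $\tilde\sigma\circ\theta$. By Proposition \ref{rigid}, $[z,y]$ extends to a ray whose end $P=MN$ satisfies $\sigma^{N\cap K_y}\ne0$. This ray and its image under $\theta$ form a $\theta$-stable line. We take $M=P\cap\theta P$, so that $\theta P=P^-$.

The pro-$p$ group $A=K_y\cap K_{\theta y}$ is $\theta$-stable. It has an Iwahori decomposition and contains $N^-\cap K_y$. Let $a\in A$, and write $\theta(a)^{-1}a=n^-mn$ accordingly. This element is inverted by $\theta$, so $n^-=\theta(n)^{-1}$ and $\theta(m)=m^{-1}$. The element $q=\sqrt m\,n$ of $P\cap A$ satisfies $\theta(q)^{-1}q=\theta(a)^{-1}a$. Hence $aq^{-1}\in A^\theta$.

It follows that $K_y=A^\theta(P\cap K_y)$. Therefore the $A^\theta$-translates of $(V^\sigma)^{N\cap K_y}$ span $V^\sigma$. Since $\lambda$ is $A^\theta$-invariant, it is nonzero on $(V^\sigma)^{N\cap K_y}$.
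\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
(2)$\Rightarrow$(3). Let $x$ and $P$ be as in (3), and let $y$ be close to $x$ in a direction of $c(P)$. The direction from $x$ to $\theta y$ lies in $c(\theta P)$, so $\theta y\ne y$. By Lemma \ref{push}, $V_x^{N\cap G_x}\subset V_y$.

(3)$\Rightarrow$(2). Suppose that $\lambda$ is nonzero on $V_y$ and $\theta y\neq y$. Put $z=z(y)$. By \eqref{inward}, we may move $y$ toward $z$ and assume that $y\in\U_z$. Let $P$ be as in Lemma \ref{line}. It is opposite to $\theta P$ at $z$, and $V_y^{N\cap K_y}\subset V_z^{N\cap G_z}$. This contradicts (3).

(2)$\Rightarrow$(1). Let $v\in V_x$. If $\lambda(gv)\ne0$, then $gx\in\B^\theta$. The orbit $Gx$ meets each compact set in finitely many points, and $H\backslash\B^\theta$ is compact. So such elements $g$ lie in finitely many double cosets $HgG_x$. Since the spaces $V_x$ span $V$, this proves (1).

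(1)$\Rightarrow$(2). Suppose that $\lambda$ is nonzero on $V_y$ and $\theta y\ne y$. By \eqref{inward}, we may move $y$ toward $z(y)$ and assume that $y$ lies in the same facet as all nearby points of $[z(y),y]$. Let $P=MN$ be as in Lemma \ref{line}. No affine root that is nonconstant on the line vanishes at $y$, so $N\cap G_y=N\cap K_y$.

Regard $\mu=\lambda e_y$ as a vector in $\tilde V_y$. By Lemma \ref{line}, $e_{N\cap K_y}\mu$ is a nonzero vector of $\tilde V_y^{N\cap G_y}$. Let $y'$ be any point of the line beyond $y$. By Proposition \ref{jacquet}, $e_{N\cap K_{y'}}\mu\ne0$. By Lemma \ref{push}, this vector lies in $\tilde V_{y'}$. Hence $e_{y'}\mu\ne0$, that is, $\lambda e_ye_{y'}\ne0$. By \eqref{inward}, $\lambda e_{y'}\ne0$. So $\lambda$ is nonzero on $V_{y'}$ for points $y'$ with $d(y',\theta y')$ arbitrarily large.

Now let $\Delta$ be a closed chamber. By Corollary \ref{consistent}, the sum of the spaces $V_x$, $x\in\Delta$, is finite-dimensional. By (1), the coefficients of its vectors are supported in $HZ\Omega$ for a single compact set $\Omega$. So if $\lambda$ is nonzero on $V_{y'}$, then $y'\in H\Omega\Delta$. The function $d(y',\theta y')$ is bounded on this set, which is a contradiction.
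\end{proof}

\section{Supercuspidal representations}

We end by specializing to supercuspidal representations. The first result holds for all $p$. It plays the role that exhaustion and the equivalence criterion \cite[Theorem 6.6]{HM} play in the tame case.

\subsection{Inducing data and equivalence}
A \emph{cuspidal datum} is a pair $(x,\rho)$ in which $\rho$ is an irreducible polystable representation of $G_x$ such that $\rho^{N\cap G_x}=0$ for every proper parabolic subgroup $MN$.

\begin{proposition}\label{data}
The map $(x,\rho)\mapsto V=\ind_{G_x}^G\rho$ is a bijection from conjugacy classes of cuspidal data to equivalence classes of irreducible supercuspidal representations. We have $V_x=\rho$, and $V_y=0$ for $y\notin Gx$.
\end{proposition}

\begin{proof}
Let $V$ be irreducible and supercuspidal. By Proposition \ref{jacquet}, $V_x^{N\cap G_x}=0$ for all $x$ and all proper $MN$. By Lemma \ref{zero}, $e_xe_y=0$ on $V$ whenever $x\ne y$. So $V=\bigoplus_xV_x$, and $G$ permutes the summands. By irreducibility, the nonzero summands form one orbit and each is irreducible under its stabilizer. Thus $V$ is induced from a cuspidal datum $(x,V_x)$.

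Conversely, let $(x,\rho)$ be a cuspidal datum, and let $V=\bigoplus_{g\in G/G_x}g\rho$ be the compactly induced representation. By Lemma \ref{zero}, $e_y$ kills $g\rho$ unless $y=gx$. This gives the stated values of $V_y$, so $V$ determines the datum up to conjugacy. By Theorem \ref{exist}, a nonzero subrepresentation of $V$ meets some $V_y$, and hence is all of $V$. Finally, $V$ has a nonzero coefficient supported in $G_x$, so it is supercuspidal.
\end{proof}

\subsection{Proof of Theorem \ref{formula}}
The first assertion is part of Proposition \ref{data}. The orbit $\mathcal O$ is discrete and closed, so the compatibility condition in Theorem \ref{main}(1) is empty. Hence
\[
\Hom_H(V,\chi)=\prod_{x\in H\backslash(\mathcal O\cap\B^\theta)}\Hom_{H_x}(V_x,\chi).
\]
The index set is finite because $H\backslash\B^\theta$ is compact. Each $V_x$ is finite-dimensional, and Theorem \ref{main}(2) evaluates the factors. \qed

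\end{document}
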